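\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\disc}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\We}{\mathrm{We}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\err}{\mathrm{err}}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{length}

\title{Classification of Rapidly Rotating Capillary Waves on a 2D Droplet}
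\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find all rotational traveling waves on a simply connected 2D droplet of irrotational ideal fluid with surface tension, at every sufficiently large Weber number $\We$. No symmetry, smallness or closeness to a disc is assumed, and the surface may overhang. Every noncircular solution has $m$ congruent, mirror symmetric lobes, and it is determined up to rotation and scaling by $m$ and $\We$. The number of solutions is $(k_*-1)\We+O(1)$, where $k_*\approx1.5212$ is an explicit constant. The proof combines a priori estimates in the limit of vanishing surface tension with a rigidity theorem for slowly modulated Crapper waves.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines all uniformly rotating states of a planar capillary drop at large Weber number. The fluid is incompressible, inviscid and irrotational, its density is one, and there is no gravity. By a \emph{rotating drop} we mean a domain $D\subset\R^2=\C$ bounded by a $C^{2,\beta}$ Jordan curve $\Gamma$, together with an angular speed $c\neq0$, for which there are a potential $\varphi$ and a constant $Q$ such that
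\begin{align}
\Delta\varphi&=0\quad\text{in }D,\label{eq:E1}\\
(cz^\perp-\nabla\varphi)\cdot n&=0\quad\text{on }\Gamma,\label{eq:E2}\\
-cz^\perp\cdot\nabla\varphi+\tfrac12|\nabla\varphi|^2+\sigma\kappa&=Q\quad\text{on }\Gamma.\label{eq:E3}
\end{align}
Here $z^\perp=(-z_2,z_1)$, $n$ is the outer normal, $\sigma>0$ is the surface tension, and the curvature $\kappa$ is positive for a disc. The sign of $c$ plays no role. The problem is invariant under rotations and under the scaling $(D,c)\mapsto(\lambda D,\lambda^{-3/2}c)$. So is the \emph{Weber number}
\[
\We=\frac{c^2R^3}{\sigma},\qquad\text{where }|D|=\pi R^2.
\]
Discs centered at the origin are solutions for every $\We$.

The linear theory is due to Rayleigh \cite{Ray}: a wave with $m$ lobes rotates at $\We=m-1/m$. Nonlinear waves were computed by Dyachenko \cite{Dya} and by Chernyavsky and Dyachenko \cite{ChDy}. They observed that waves with many lobes resemble Crapper's explicit capillary waves on deep water \cite{Cra}, up to the one which touches itself. Moon and Wu \cite{MW} proved that a global curve of symmetric solutions bifurcates from the disc at each of Rayleigh's speeds, and left the shape of the solutions far along the curves open. Bifurcation without imposed symmetry was studied by La Scala \cite{LS}, and three-dimensional rotating waves were constructed by Baldi, Julin and La Manna \cite{BJL}.

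Bifurcation theory says nothing about solutions which are not connected to the disc, and much less is known about uniqueness than about existence. The closest earlier result is that of Zhang, Zhang and Zhu \cite{ZZZ}, who also allow vorticity. They consider symmetric waves of large speed whose Riemann maps have $\log|Z'|$ bounded in $C^{0,\gamma}$, $\gamma>1/2$. They show that such waves approach a circle, and that nearby waves gain an additional rotational symmetry. Their hypothesis confines the waves to vanishing steepness. For a fluid in rigid rotation the problem is an ordinary differential equation, and they follow its branches to self-contact. The irrotational problem is nonlocal, and we know of no such reduction. Moving plane arguments are not available either, since at a point of tangency the curvature and the speed are ordered in opposite ways.

To state our result, put
\begin{equation}\label{eq:sstar}
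\frac1{s_*}=\max_{0<t<\pi}\Big(\frac{2\sin t}{t}-\cos t\Big),\qquad k_*=\frac1{\sqrt{1-s_*^2}}.
\end{equation}
Numerically, $s_*\approx0.7536$ and $k_*\approx1.5212$.

\begin{thm}\label{thm:main}
There are constants $m_0$ and $W_0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every integer $m\ge m_0$ there is a smooth arc of rotating drops $D_{m,s}$, $0\le s<s_m$, where $s_m=s_*+O(1/m)$ and $D_{m,0}$ is a disc. For $s>0$ the drop has $m$-fold rotational symmetry and a reflection symmetry, and $|z|$ decreases strictly along $\Gamma$ from each of its $m$ crests to the next trough. Along the arc the Weber number decreases strictly from $m-1/m$ to a limit $W_m=m/k_*+O(1)$. As $s\to s_m$, the boundary converges to a smooth curve which touches itself at exactly $m$ points.
\item Every rotating drop with $\We\ge W_0$ is either a disc or, up to rotation and scaling, one of the drops $D_{m,s}$.
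\end{enumerate}
Consequently, for $\We\ge W_0$ there is, up to rotation and scaling, exactly one noncircular rotating drop for each $m\geq m_0$ with $W_m<\We<m-1/m$, and there are no others. Their number is $(k_*-1)\We+O(1)$.
\end{thm}

\begin{rmk}
\begin{enumerate}
\item The main assertion is (b). It assumes no bound on the diameter, perimeter, curvature, chord-arc constant or fluid speed. At large Weber number it excludes asymmetric drops, drops with unequal lobes, secondary bifurcations and isolated branches.
\item Magnified by the factor $m$, the boundary of $D_{m,s}$ converges to a Crapper wave; see \eqref{eq:profile}. This confirms the observation of \cite{ChDy}, and shows that it describes every solution.
\item Near the disc the arcs are, after rescaling, the curves of \cite{MW}. There the Bernoulli constant is normalized to $Q=\sigma$. We shall see that $Q$ changes sign along each arc, so that this normalization misses almost two thirds of the drops counted above (Remark \ref{rmk:Q}).
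\item The constant $W_0$ comes from compactness arguments and is not explicit. We do not classify the drops with $\We<W_0$. Simple connectivity is used in an essential way.
\end{enumerate}
\end{rmk}

Large Weber number means small surface tension, so the limit is singular. There are two main difficulties. The first is that nothing is known about the shape at the outset. The drop might be thin, it might have necks, or many fingers of air might reach into it and together exert a force of order one. We bound the number of fingers at the capillary scale, deduce two-sided bounds on the fluid speed, and then show that the drop is close to a disc. At the capillary scale its boundary is then close to a Crapper wave near every point. The second difficulty is that the amplitude and phase of this wave may drift over the roughly $\We$ wavelengths of the boundary. The interaction kernels decay only algebraically, so the usual center manifold theorems do not apply. We measure the failure of the boundary to be an exact periodic wave by a number $E$, and we show by a blow-up argument on two scales that $E=0$.

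Section \ref{sec:holo} reformulates the problem in holomorphic coordinates. Section \ref{sec:apriori} contains the a priori estimates. Section \ref{sec:limit} treats the limiting problem and its linearization. Part (a) of the theorem is proved in Section \ref{sec:exist} and part (b) in Section \ref{sec:unique}.

\section{Holomorphic Coordinates}\label{sec:holo}

By \eqref{eq:E1} and \eqref{eq:E2}, the relative velocity is $\nabla\varphi-cz^\perp=c\nabla^\perp\Psi$, where $\Psi$ is the torsion function of $D$. Choose a unit of length $\ell$ and put $\eps=\sigma/(c^2\ell^3)$ and $b=2Q/(c^2\ell^2)$. In this unit the problem is equivalent to
\begin{equation}\label{eq:phys}
\Delta\Psi=-2\ \text{ in }D,\qquad \Psi=0\ \text{ and }\ 2\eps\kappa+q^2=b+|z|^2\ \text{ on }\Gamma,
\end{equation}
where $q=|\nabla\Psi|$. The curve $\Gamma$ is smooth by Schauder estimates, and in fact analytic \cite{MW}.

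Suppose that $0\in D$, and let $\ell$ be the conformal radius of $D$ at $0$. Let $Z$ be the Riemann map from the unit disc onto $D$ with $Z(0)=0$ and $Z'(0)=1$. For $\zeta=x+iy$, $y\ge0$, write
\[
Z'(e^{i\eps\zeta})=e^{f(\zeta)},\qquad f=u+i\theta,\qquad Z(e^{i\eps\zeta})=e^{i\eps\zeta}G(\zeta),
\]
with $f\to0$ as $y\to\infty$. On the real axis $u$ has period $2\pi/\eps$ and mean zero. We identify bounded functions on the real axis with their harmonic extensions. We write $P_y$ for the Poisson kernel and $\Lambda=-\p_y|_{y=0}$.

The arclength element is $\eps e^u\,dx$ and $\theta_x=\Lambda u$, so $\eps\kappa=e^{-u}(\eps+\Lambda u)$. In the coordinate $\zeta$ we have $\Delta\Psi=-2\eps^2e^{-2\eps y+2u}$. Put $\mu=\eps^{-1}\Psi_y|_{y=0}$, so that $q=\mu e^{-u}$. Then \eqref{eq:phys} becomes
\begin{equation}\label{eq:main}
\Lambda u+\eps=\cP e^u-\cQ e^{-u},\qquad \cP=\tfrac12(b+|G|^2),\qquad\cQ=\tfrac12\mu^2,
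\end{equation}
where
\begin{equation}\label{eq:Gmu}
G(x)=\eps\int_0^\infty e^{-\eps y}e^{f(x+iy)}\,dy,\qquad
\mu(x)=2\eps\int_0^\infty e^{-2\eps y}\big(P_y*e^{2u(\cdot,y)}\big)(x)\,dy.
\end{equation}
Since $2\Psi=P_y*|G|^2-e^{-2\eps y}|G(\zeta)|^2$, we also have
\begin{equation}\label{eq:Gmu2}
G=\eps(\eps+\Lambda)^{-1}e^f,\qquad \mu=\Rea(\overline Ge^f)-\frac1{2\eps}\Lambda|G|^2.
\end{equation}
These formulas make sense, and agree, for a mean zero function $u$ of \emph{any} period. We shall use such solutions of \eqref{eq:main} for comparison. A solution gives a rotating drop exactly when $2\pi/\eps$ is a period and the closed curve $e^{i\eps x}G(x)$ is simple, because $Z$ is then univalent by the argument principle.

\section{A Priori Estimates}\label{sec:apriori}

The goal of this section is the following result.

\begin{prop}\label{prop:apriori}
There is a constant $C_0$ such that, along any sequence of rotating drops with $\We\to\infty$, we eventually have $0\in D$ and $|u|\le C_0$. Moreover $\eps\to0$, and $\cP\to\frac12$ and $\cQ\to\frac12$ uniformly.
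\end{prop}

It suffices to show that every such sequence has a subsequence for which this holds with some constant. We suppress the index of the sequence. Until the end of the section the unit of length is $\ell=\max_\Gamma|z|$, so that $\eps\le1/\We\to0$. We write
\[
B(z)=b+|z|^2,
\]
and $\disc_r(z)$ for the open disc of radius $r$ about $z$. Radii are tacitly perturbed so that circles meet $\Gamma$ transversally. We call $D$ the liquid and $\C\setminus\overline D$ the air. Constants in $\lesssim$ and $\approx$ do not depend on the drop.

\subsection{Preliminaries}
Extend $\Psi$ by zero. Then $0\le\Psi\le\frac12$ and $\Delta\Psi=q\,ds|_\Gamma-2\cdot1_D$. In particular $\int_\Gamma q=2|D|$. Multiplying the boundary condition by $X\cdot n$, for a vector field $X$, and using Rellich's identity gives
\begin{equation}\label{eq:var}
2\eps\int_\Gamma\dv_\Gamma X=\int_D\Big(\dv(BX)+|\nabla\Psi|^2\dv X-2\nabla X(\nabla\Psi,\nabla\Psi)+4X\cdot\nabla\Psi\Big).
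\end{equation}
If $X$ is supported in a disc, this holds separately for each liquid component in the disc. Constant fields give $\int_Dz=0$. Hence $\Gamma$ has diameter at least $1$, and it meets every circle of radius less than $\frac12$ centered on it. Define
\[
\cM(z,r)=\sup_{\disc_r(z)}\Psi,\qquad\cF(z,r)=\int_{\Gamma\cap\disc_r(z)}q.
\]

\begin{lemma}\label{lem:tools}
Let $z\in\Gamma$ and $0<t\le r\le\frac18$.
\begin{enumerate}[label=(\roman*)]
\item If $v\ge0$ is continuous, $\Delta v\ge-2$ in $\disc_r(z)$ and $v=0$ on $\Gamma$, then
\[
\sup_{\disc_t(z)}v\lesssim(t/r)^{1/2}\Big(\sup_{\disc_r(z)}v+r^2\Big).
\]
\item $\cF(z,r)\lesssim\cM(z,2r)+r^2$ and $\cM(z,r)\lesssim\cF(z,2r)+r^2$.
\item Let $\Omega$ be a component of $\disc_r(z)\setminus\Gamma$. Put $\kappa_\Omega=\kappa$ if it is liquid and $\kappa_\Omega=-\kappa$ if it is air. Then $\int_{\Gamma\cap\p\Omega}\kappa_\Omega\le2\pi$. If $\kappa_\Omega\ge-1/(4r)$, then $\len(\p\Omega)\lesssim r$ and $\int_{\Gamma\cap\p\Omega}|\kappa|\lesssim1$.
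\item Let $\Omega$ be the liquid component in $\disc_r(z)$ adjacent to $z$. If $|\kappa|\lesssim1/r$ on the arc of length $r$ centered at $z$, then $q(z)\lesssim r+r^{-1}\sup_\Omega\Psi$.
\item If $z$ is a point of $\Gamma$ nearest to $p\in D$, and $d=|p-z|\geq t$, then
\[
|\nabla\Psi(p)|+\Psi(p)/d\lesssim d+\min\{q(z),\cM(z,t)/t\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For subharmonic $v$ this is Beurling's projection theorem \cite[Chapter III]{GM}. In general, majorize $v$ by the solution of a Dirichlet problem in $\disc_r(z)\setminus\Gamma$ and split the source over dyadic annuli. Apply the theorem to each piece in the disc enclosed by its annulus, and sum.

(ii) For the first inequality, test $\Delta\Psi$ with a cutoff function. For the second, write $\Psi=h-N+T$ in $\disc_{2r}(z)$, where $h\ge0$ is harmonic, $N$ is the Green potential of $q\,ds$, and $0\le T\lesssim r^2$. Then $h\le N$ on $\Gamma$. There is a probability measure on $\Gamma\cap\disc_r(z)$ for which the distance to $z$ is uniformly distributed in $(0,r)$, and its Green potential is bounded by an absolute constant. Integrating against it gives $\inf_{\disc_r(z)}h\lesssim\cF(z,2r)$. Now use Harnack's inequality.

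(iii) The domain $\Omega$ is a Jordan domain with convex corners, so the first claim follows from the Gauss--Bonnet formula. Let $P$ be its perimeter and $V$ the total variation of its tangent angle. Integration by parts gives F\'ary's inequality $P\le rV$. Under the stated hypothesis Gauss--Bonnet gives $V\le2\pi+P/(2r)$. Hence $V\le4\pi$.

(iv) Near $z$ the arc is a graph, and it has a tangent disc of radius $\gtrsim r$ on its outer side. On its inner side $\Psi1_\Omega$ is a subsolution which vanishes on the graph. Compare it with a radial barrier.

(v) In $\disc_d(p)$ the function $\Psi-\frac12(d^2-|\cdot-p|^2)$ is harmonic and nonnegative. Apply the gradient estimate, and Harnack's inequality along the radius ending at $z$.
\end{proof}

We have $-\kappa\ge-B/(2\eps)$. Applying (iii) with $r=\sqrt\eps$ to the air component adjacent to $z$ therefore gives
\begin{equation}\label{eq:Blower}
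B\ge-9\sqrt\eps\quad\text{on }\Gamma.
\end{equation}

\subsection{The capillary scale}
For $z\in\Gamma$ put
\[
L=L(z)=\frac{\eps}{100(|B(z)|+\sqrt\eps)},\qquad\tau=\frac{L^3}{\eps}\le\sqrt\eps.
\]
On $\Gamma\cap\disc_{20L}(z)$ the function $L(\cdot)$ differs from $L$ by a factor of at most $2$, and $\kappa\le1/(200L)$. Thus the second part of Lemma \ref{lem:tools}(iii) applies to air components at this scale. The natural size of $\Psi$ at this scale is $\sqrt{\eps L}$. The source term contributes only $L^2=\sqrt\tau\sqrt{\eps L}$.

The curvature has no lower bound yet. The next lemma provides one where $\Psi$ is small.

\begin{lemma}\label{lem:epsreg}
There is $\delta>0$ such that the following holds. Let $z\in\Gamma$ and $r\le L(z)$. Let $\Omega$ be a union of liquid components in $\disc_r(z)$ with $\sup_\Omega\Psi\le\delta\sqrt{\eps r}$. Then
\[
q\lesssim t+t^{-1}\sup_\Omega\Psi\quad\text{on }\Gamma\cap\p\Omega\cap\disc_{r/4}(z),\quad\text{for all }0<t\le r/4.
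\]
\end{lemma}

\begin{proof}
Let $d$ be the distance to $\p\disc_{3r/4}(z)$, and let $z'$ maximize $q^2d$ on $\Gamma\cap\p\Omega\cap\disc_{3r/4}(z)$. Suppose that the maximum exceeds $\eps$, and put $t=\eps/q(z')^2<d(z')$. On $\Gamma\cap\p\Omega\cap\disc_{t/2}(z')$ we have $q^2\le2\eps/t$, and hence $|\kappa|\lesssim1/t$. Apply Lemma \ref{lem:tools}(i) to $\Psi1_\Omega$ in $\disc_{r/4}(z')$. It gives $\Psi\lesssim(\delta+\sqrt\tau)\sqrt{\eps t}$ on $\Omega\cap\disc_t(z')$, a bound which is trivial if $t>r/4$. By Lemma \ref{lem:tools}(iv), $q(z')\lesssim(\delta+\sqrt\tau)q(z')$. This is impossible for small $\delta$ and $\eps$. Hence $q^2\le4\eps/r$ and $|\kappa|\lesssim1/r$ on $\Gamma\cap\p\Omega\cap\disc_{r/2}(z)$. Apply Lemma \ref{lem:tools}(iv) once more.
\end{proof}

The two sides of a thin layer of stagnant liquid bend in opposite directions. This limits how thin the layer can be.

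\begin{lemma}\label{lem:thin}
Let $z\in\Gamma$, let $L$ be within a factor $2$ of $L(z)$, and let $\Omega$ be the liquid component in $\disc_{L/4}(z)$ adjacent to $z$. Suppose that $|\Omega|/L^2$ is sufficiently small, and that $q^2\le\eta\eps/L$ on $\Gamma\cap\p\Omega\cap\disc_{L/32}(z)$, where $\eta\le1$. Then there is an open set $\Omega'\subset\Omega$ with $z\in\p\Omega'$ and
\[
\frac L\eps\sup_{\Omega'}|B|+\tau\lesssim\frac{|\Omega'|}{L^2}+\eta.
\]
\end{lemma}

\begin{proof}
Take $L$ as the unit of length. Near $z$ the curvature of $\Gamma\cap\p\Omega$ is then $j+O(\eta)$, where $j=LB/(2\eps)$ satisfies $|j|+|\nabla j|\lesssim1$ and $\nabla^2j=\tau I$. Choose axes so that the arc through $z$ is a graph $g_1$ with $g_1(0)=g_1'(0)=0$ and liquid above it. Since the area is small, another arc of $\p\Omega$ passes just above $z$. Disjoint arcs of bounded curvature are nearly parallel where they are close. So all such arcs are graphs over a fixed interval. Let $g_2$ be the lowest one above $z$. Over a smaller fixed interval $I\ni0$ no arc enters the region between $g_1$ and $g_2$, since it would continue as a graph up to the vertical axis. Let $\Omega'$ be this region.

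Put $w=g_2-g_1>0$, $J(t)=j(t,g_1(t))$ and $N_i=(1+g_i'^2)^{3/2}$. The curvature is $g_1''/N_1$ on the lower graph and $-g_2''/N_2$ on the upper one. Therefore
\[
w''=-(N_1+N_2)J+O(w+\eta),\qquad J''=\tau(1+g_1'^2)+O(|J|+\eta).
\]
We claim that $\|w\|_{C^1(I)}+\|J\|_{C^1(I)}+\tau\lesssim\int_Iw+\eta$. If not, divide $(w,J,\tau)$ by the left side along a sequence of counterexamples and pass to a $C^1$ limit. The limit has norm one and has $w=0$. The first equation then gives $J=0$, and the second gives $\tau=0$. This contradiction proves the claim. Finally, $|j|\lesssim|J|+w$ on $\Omega'$.
\end{proof}

We can now count the fingers of air. For $z\in\Gamma$, let $N(z)$ be the number of air components in $\disc_{2L}(z)$ which meet $\disc_L(z)$. Let $N^*(z)$ be the supremum of $N$ on $\Gamma\cap\disc_{4L}(z)$. Lemma \ref{lem:tools}(iii), a covering argument and the boundary condition give
\begin{equation}\label{eq:Nbounds}
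\len(\Gamma\cap\disc_{4L}(z))\lesssim N^*L,\qquad\int_{\Gamma\cap\disc_{4L}(z)}q^2\lesssim\eps N^*.
\end{equation}
By the Cauchy--Schwarz inequality and Lemma \ref{lem:tools}(i) and (ii),
\begin{equation}\label{eq:S}
S(z):=\frac{\cM(z,2L)}{\sqrt{\eps L}}\lesssim\min\{N^*(z),\eps^{-1/2}\}.
\end{equation}

\begin{lemma}\label{lem:count}
Let $z\in\Gamma$. If $B(z)\ge\frac12\eps^{3/7}$, then $N(z)\lesssim1$. If $|z|\ge\eps^{1/20}$, then $N(z)\le\eps^{-1/10}$.
\end{lemma}

\begin{proof}
Suppose that $N=N(z)\ge C(1+S^{1/10})$ with $C$ large. At least $2N$ arcs of $\Gamma$ cross the annulus $\disc_{2L}(z)\setminus\overline{\disc_L(z)}$, and a liquid component in the annulus is adjacent to at most two of them. Hence at least $N/2$ such components have area $\lesssim L^2/N$ and are adjacent to a crossing arc. For each of these, choose $z_i$ on that arc with $|z_i-z|=3L/2$. Let $\Omega_i$ be the liquid component in $\disc_{L/4}(z_i)$ adjacent to $z_i$. The sets $\Omega_i$ are disjoint.

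The function $v=\Psi1_{\Omega_i}$ satisfies $\Delta v\ge-2\cdot1_{\Omega_i}$ in $\disc_{L/4}(z_i)$. By the mean value inequality, its supremum on a slightly smaller concentric disc is $\lesssim N^{-1}(\sup v+L^2\log N)$. Eleven applications give
\[
v\lesssim N^{-11}S\sqrt{\eps L}+L^2N^{-1}\log N\quad\text{in }\disc_{L/8}(z_i).
\]
Apply Lemma \ref{lem:epsreg} with $r=L/8$ and $t=L/\sqrt N$. It shows that Lemma \ref{lem:thin} applies to $\Omega_i$ with
\[
\eta\lesssim N^{-21}S^2+\tau N^{-1}\log^2N.
\]
Writing $|\Omega_i'|=\alpha_iL^2$, where $\alpha_i\lesssim1/N$, we obtain
\begin{equation}\label{eq:thinconc}
\frac L\eps\sup_{\Omega_i'}|B|+\tau\lesssim\alpha_i+\eta.
\end{equation}
The right side is small. By the definition of $L$, this forces $|B(z)|\le\sqrt\eps$.

Thus $N\lesssim1+S^{1/10}$ wherever $|B|>\sqrt\eps$. By \eqref{eq:S}, at such points $N\lesssim\eps^{-1/20}$ and $N\lesssim(N^*)^{1/10}$. If $N$ exceeds a suitable absolute constant at such a point, it is therefore at least twice as large at some point within distance $4L$. Starting where $B\ge\frac12\eps^{3/7}$, we can repeat this step $\log(1/\eps)$ times without leaving $\{B>\sqrt\eps\}$. This contradicts $N\lesssim\eps^{-1/20}$ and proves the first assertion.

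Now suppose that $N(z)>\eps^{-1/10}$ and $|z|\ge\eps^{1/20}$. Then \eqref{eq:thinconc} holds, $|B(z)|\le\sqrt\eps$, $L\approx\tau\approx\sqrt\eps$ and $\eta=o(\tau)$. Hence $\alpha_i\gtrsim\sqrt\eps$, and $\Omega_i'$ lies in $\{|B|\lesssim\alpha_iL\}\cap\disc_{2L}(z)$. This set has area $\lesssim\alpha_iL^2/|z|$. So at most $C/|z|$ of the numbers $\alpha_i$ lie in any one dyadic interval. Therefore $N\lesssim|z|^{-1}\log(1/\eps)$, a contradiction.
\end{proof}

Let $\Gamma_+=\Gamma\cap\{B\ge\eps^{3/7}\}$.

\begin{lemma}\label{lem:speed}
On $\Gamma_+$ we have $q\approx\sqrt B$. Moreover, there is $c_1>0$ such that $\Psi(z-tn)\gtrsim t\sqrt{B(z)}$ for $z\in\Gamma_+$ and $0<t\le c_1L(z)$.
\end{lemma}

\begin{proof}
We first prove the upper bound, at any $z\in\Gamma$ with $B(z)\ge\frac34\eps^{3/7}$. There $N^*\lesssim1$. The set $\Gamma\cap\disc_L(z)$ is covered by boundedly many arcs of bounded total curvature. Hence $\len(\Gamma\cap\disc_r(z))\lesssim r$ for $r\le L$. Let $r_i=2^{-i}L$, and let $m_i$ be the integral of $q^2$ over $\Gamma\cap\disc_{r_i}(z)\setminus\disc_{r_{i+1}}(z)$. Then $\cF(z,r_j)\lesssim\sum_{i\ge j}(r_im_i)^{1/2}$. By Young's inequality and \eqref{eq:Nbounds},
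\[
\sum_{j\geq0}\frac{\cF(z,r_j)^2}{r_j}\lesssim\sum_{i\geq0}m_i\lesssim\eps.
\]
By Lemma \ref{lem:tools}(ii), we thus have $\cM(z,r_j)\le\delta\sqrt{\eps r_j}$ for some $j\lesssim1$. Lemma \ref{lem:epsreg} gives $q(z)^2\lesssim\eps/L\lesssim B(z)$.

For the lower bound let $z\in\Gamma_+$. Measure lengths in units of $L$ and $\Psi$ in units of $\sqrt{\eps L}$. On any fixed disc about $z$ we then have
\[
\kappa=\tfrac1{200}-\tfrac12q^2+o(1),\qquad q\lesssim1,\qquad\Delta\Psi=-2\sqrt\tau=o(1).
\]
Also $\cM(z',r)\lesssim r$ for boundary points $z'$ and $r\le\frac12$, by Lemma \ref{lem:tools}(ii).

Suppose that the inner normal at one of these boundary points first meets $\Gamma$ at a distance $d\le t_0^2$, where $t_0$ is a small constant. As in Lemma \ref{lem:thin}, two graphs bound a liquid layer there. Its width satisfies $w(t)\lesssim d+t^2$. In a disc of radius $\approx t_0$ the layer fills a fraction $O(t_0)$ of the area. The mean value inequality gives $\Psi\lesssim t_0^2$ in the layer, and Lemma \ref{lem:tools}(iv) gives $q\lesssim t_0$ on both graphs for $|t|\le t_0$. If $t_0$ is small enough, it follows that $w''\le-\frac1{200}$ there. Since $w>0$, we get $d=w(0)\ge t_0^2/400$.

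So $\Gamma$ has bounded curvature and a liquid collar of uniform width. Hence $\Psi$ is bounded in $C^{1,1/2}$ up to the boundary. The Harnack and Hopf inequalities in the collar give $q(z'')\lesssim q(z')+o(1)$ whenever $z'$ and $z''$ are within unit arclength of each other. If $q(z)\to0$ along a sequence, then $q\to0$ on arbitrarily long arcs about $z$, and these arcs converge to a circle traversed several times. One turn would then lie in the collar of another, which is impossible. Hence $q(z)\gtrsim1$. The last assertion follows from the $C^{1,1/2}$ bound.
\end{proof}

\subsection{The macroscopic limit}
Let $z_{\max}\in\Gamma$ have modulus one, and put $B_{\max}=B(z_{\max})=b+1$. This number is positive because $\kappa(z_{\max})>0$.

\begin{lemma}\label{lem:area}
The constant $b$ is bounded, and $|D|$ is bounded away from zero.
\end{lemma}

\begin{proof}
If $b\ge1$, Lemma \ref{lem:speed} gives $\sqrt b\lesssim\int_\Gamma q\le2\pi$. So $b$ is bounded.

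Suppose that $|D|\to0$. Then $\int_\Gamma q\to0$, and Lemma \ref{lem:speed} near $z_{\max}$ shows that $B_{\max}\to0$. By \eqref{eq:Blower}, $\Gamma$ lies in an annulus of width $O(B_{\max}+\sqrt\eps)$ along the unit circle. Since its area is small, $D$ lies there too. Hence $\Psi\lesssim(B_{\max}+\sqrt\eps)^2$. If $B_{\max}\ge2\eps^{3/7}$, we get the contradiction
\[
B_{\max}^{3/2}\lesssim\cF(z_{\max},B_{\max}/4)\lesssim B_{\max}^2.
\]
Thus $\Psi\lesssim\eps^{6/7}$, while $\sqrt{\eps L}\gtrsim\eps^{11/14}$. Lemma \ref{lem:epsreg} now gives $q^2=o(|B|+\sqrt\eps)$ on all of $\Gamma$. Lemma \ref{lem:tools}(iii), applied with $r=\sqrt\eps$ to the liquid component adjacent to $z_{\max}$, then gives $B_{\max}\lesssim\sqrt\eps$.

A continuous branch of $\arg z$ exists on $\overline D$. Magnify $\Gamma$ by $\eps^{-1/2}$ about a point where it is largest. Parametrized by arclength, the curves converge locally in $C^2$ to a curve $(X(t),Y(t))$, $t\in\R$, with $X$ bounded above. Here $Y$ is the limit of $B/(2\sqrt\eps)$. For a suitable orientation,
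\[
X'=\cos\vartheta,\qquad Y'=\sin\vartheta,\qquad\vartheta'=Y.
\]
So $\vartheta$ solves the pendulum equation and $X'+Y^2/2$ is constant. At an equilibrium or on a separatrix, $X$ is not bounded above. Hence $Y$ oscillates periodically between two turning points, and $X$, being bounded above, is periodic too. By symmetry about the turning points, the rising and falling arcs are graphs $X=X_0\pm g(Y)$ with $g\not\equiv0$ and $g=0$ at the ends. On the rising arc,
\[
\int g\,dY=-\int Y\,dX=-\int\cos\vartheta\,d\vartheta=0.
\]
So $g$ changes sign and the two arcs cross. Then $\Gamma$ crosses itself, a contradiction.
\end{proof}

Near points where $B$ stays away from zero and is positive, Lemmas \ref{lem:tools} and \ref{lem:speed} show that $\Psi$ is uniformly Lipschitz. They also show that, for $z\in\Gamma$ there and all $r$ below a fixed constant,
\begin{equation}\label{eq:nondeg}
\len(\Gamma\cap\disc_r(z))\lesssim r,\qquad\cM(z,r)\gtrsim r.
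\end{equation}
Take centers $p$ with $B(p)\to B_0>0$ and radii $r$ with $\eps\ll r\ll1$. Suppose that $r^{-1}\Psi(p+r\,\cdot)\to v$ locally uniformly and $1_D(p+r\,\cdot)\to\chi$ weakly-$*$. We then call $(v,\chi)$ a \emph{mesoscopic limit}. The function $v$ is Lipschitz, nonnegative and subharmonic. Where it is positive, it is harmonic and $\chi=1$. The gradients converge strongly in $L^2_{\rm loc}$, because the identity $2|\nabla v|^2=\Delta v^2$ holds for the limit and, up to $o(1)$, along the sequence. By \eqref{eq:var} and \eqref{eq:nondeg},
\begin{equation}\label{eq:varlim}
\int\Big((B_0\chi+|\nabla v|^2)\dv X-2\nabla X(\nabla v,\nabla v)\Big)=0
\end{equation}
for compactly supported $X$. By a diagonal argument, a limit of translates and dilates of a mesoscopic limit is again one.

Thus $(v,\chi)$ is a variational solution of the Bernoulli problem, as studied in \cite{KW}. Identity \eqref{eq:varlim} alone allows $v=\lambda|z_2|$ with any $\lambda$. Simple connectivity rules this out.

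\begin{lemma}\label{lem:halfplane}
Let $(v,\chi)$ be a mesoscopic limit with $v\not\equiv0$. If $v=\lambda z_2$ and $\chi=1$ for $z_2>0$, then $0<\lambda^2\le B_0$.
\end{lemma}

\begin{proof}
Let $\lambda_-=\sup_{z_2<0}v/|z_2|$. Take a maximizing sequence, and rescale about its projections on the axis so that its points move to $(0,-1)$. By the strong maximum principle the limit equals $\lambda_-|z_2|$ for $z_2<0$. So we may assume that $v$ has this form. By \eqref{eq:varlim} with vertical $X$, the function $B_0\chi-(\p_2v)^2$ does not depend on $z_2$. If $\lambda_-=0$, then $\lambda>0$ and $B_0-\lambda^2\ge0$, as claimed.

If $\lambda_->0$, then $\chi=1$ and $\lambda=\lambda_-$. The rescaled drops eventually contain any compact subset of $\{z_2\ne0\}$, and they have boundary points tending to the origin. Consider the unit discs about $(2,0)$ and $(-2,0)$. Suppose that each contains a liquid path from $(\pm2,\frac12)$ to $(\pm2,-\frac12)$. Together with two horizontal segments, these paths form a liquid loop around a boundary point, which is impossible. So in one of the discs the liquid component containing the upper point converges to the upper half disc. Applying \eqref{eq:var} to that component alone gives $\lambda^2=B_0$.
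\end{proof}

The next proof combines the dilation identity with a sign for the pressure, as in \cite{ZZZ}. The blow-up at a maximum of the gradient is modeled on \cite{AC}.

\begin{lemma}\label{lem:disc}
We have $b\to0$ and $\Psi\to\frac12(1-|z|^2)_+$ uniformly.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:tools}(i) and interior estimates, $\Psi$ is bounded in $C^{0,1/2}$. Pass to a subsequence along which $\Psi\to\Psi_\infty$ uniformly, $1_D\to\chi$ weakly-$*$, and $b\to b_\infty$. Put $B_\infty=b_\infty+|z|^2$ and $D_\infty=\{\Psi_\infty>0\}$. In $D_\infty$ we have $\chi=1$ and $\Delta\Psi_\infty=-2$. The identity $\int|\nabla\Psi|^2=2\int\Psi$ holds for $\Psi_\infty$ as well, so the gradients converge strongly in $L^2$. Points of $\p D_\infty$ are limits of points of $\Gamma$. By \eqref{eq:Blower}, $B_\infty\ge0$ on $\p D_\infty$, and $\chi B_\infty\ge0$ almost everywhere outside $D_\infty$.

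\emph{Step 1: the dilation identity.} Lemma \ref{lem:speed} gives $\len(\Gamma_+)\lesssim\eps^{-3/14}$. On $\Gamma\setminus\Gamma_+$ we have $L\gtrsim\eps^{4/7}$. Cover the part of this set outside a fixed disc about the origin by discs $\disc_{L(z)}(z)$ with bounded overlap. By \eqref{eq:Nbounds} and Lemma \ref{lem:count}, its length is $\lesssim\eps^{-1/10-4/7}$. Hence the left side of \eqref{eq:var} tends to zero if $X$ vanishes near the origin. Take $X=z$, cut off near the origin, pass to the limit, and then remove the cutoff. Since $\int z\cdot\nabla\Psi_\infty=-\int|\nabla\Psi_\infty|^2$, the result can be written as
\begin{equation}\label{eq:virial}
\int\chi\big(B_\infty-|\nabla\Psi_\infty|^2\big)+\int\chi\,|\nabla\Psi_\infty+z|^2=0.
\end{equation}

\emph{Step 2: a gradient bound.} Let $p\in D_\infty$ and $d=\dist(p,\p D_\infty)$. We claim that
\begin{equation}\label{eq:gradbd}
|\nabla\Psi_\infty(p)|+\Psi_\infty(p)/d\lesssim(|B_\infty(p)|+d)^{1/2}.
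\end{equation}
Let $z$ be a limit of points of $\Gamma$ nearest to $p$, so that $|p-z|=d$. If these points lie in $\Gamma_+$, use Lemmas \ref{lem:tools}(v) and \ref{lem:speed}. If they do not and $z\ne0$, use Lemma \ref{lem:tools}(v) with $t=L$. By \eqref{eq:S} and Lemma \ref{lem:count}, at these points $\cM(\cdot,L)/L\lesssim\eps^{-1/10+3/14}\to0$. In both cases the left side of \eqref{eq:gradbd} is $\lesssim B_\infty(z)^{1/2}+d$.

In the remaining case $z=0$, $b_\infty=0$ and $d=|p|$. The circle of radius $|p|$ about the origin then meets $\Gamma$. Move along it from $p$ to the first point $p'$ at distance $d/2$ from $\p D_\infty$. The previous cases give $\Psi_\infty(p')\lesssim d^2$. Harnack's inequality gives $\Psi_\infty(p)\lesssim d^2$, and \eqref{eq:gradbd} follows.

\emph{Step 3: the sign of the pressure.} The function $|\nabla\Psi_\infty|^2-B_\infty$ is bounded in $D_\infty$. It is subharmonic, since its Laplacian is $2|\nabla^2\Psi_\infty|^2-4\ge0$. Suppose that its supremum $\gamma$ is positive. It is then approached along points $p_j\to z\in\p D_\infty$, and $B_0=B_\infty(z)>0$ by \eqref{eq:gradbd}. Rescale $\Psi_\infty$ about $p_j$ by $\dist(p_j,\p D_\infty)$. We obtain a mesoscopic limit with $|\nabla v|^2\le B_0+\gamma$, and with equality at a point where $v>0$. So $\nabla v$ is constant on a component of $\{v>0\}$, which must be a half plane. This contradicts Lemma \ref{lem:halfplane}.

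Both integrands in \eqref{eq:virial} are therefore nonnegative, and so both vanish. Thus $\chi=1_{D_\infty}$ and $\nabla\Psi_\infty=-z$ in $D_\infty$. This set is nonempty by Lemma \ref{lem:area}. Hence it is a disc about the origin, and $b_\infty=0$. Its radius is one, by \eqref{eq:nondeg} at $z_{\max}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
By Lemma \ref{lem:disc}, $D$ lies between two discs about $0$ whose radii tend to one. So its conformal radius tends to one, and the present unit of length is asymptotically that of Section \ref{sec:holo}. Also $\cP\to\frac12$, $\Gamma=\Gamma_+$ and $q\approx1$. Since $e^u=\mu/q$, it remains to prove that $\mu\to1$ uniformly.

We first show that
\begin{equation}\label{eq:lineargrowth}
\Psi(p)\gtrsim\dist(p,\Gamma)\qquad\text{for }p\in D.
\end{equation}
Suppose that $\Psi(p)/d\to0$, where $d=\dist(p,\Gamma)$. Then $d\to0$ by Lemma \ref{lem:disc}. Also $d/\eps\to\infty$, by Lemma \ref{lem:speed} and Harnack's inequality in $\disc_d(p)$. Rescale by $d$ about the nearest boundary point. We obtain a mesoscopic limit with $v=0$ and $\chi=1$ on a disc whose boundary passes through the origin. A further blow-up at the origin turns the disc into a half plane, and the limit is nonzero by \eqref{eq:nondeg}. This contradicts Lemma \ref{lem:halfplane}.

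We finish with a boundary Harnack estimate with a right-hand side (compare \cite{AS}). For small $t$, let $T_t$ solve $\Delta T_t=-2$ in the layer $\{0<\Psi<t\}$ and vanish outside it. By \eqref{eq:lineargrowth}, the layer lies within distance $O(t)$ of $\Gamma$. Lemma \ref{lem:tools}(i), with $r$ a large multiple of $t$, gives $\sup T_t\le\frac12\sup T_t+Ct^2$. Since $\Psi$ is superharmonic in $D$, the maximum principle now gives $T_t-T_{t/2}\lesssim t\Psi$. Summing over dyadic values of $t$, we get $0\le T_t\lesssim t\Psi$.

Let $g_D=-\log|Z^{-1}|$ be the Green function of $D$ with pole at $0$. It converges locally to $-\log|z|$. So $g_D=t(1+O(t)+o(1))$ on $\{\Psi=t\}$. The function $\Psi-T_t$ is harmonic in the layer and equals $t$ on this set. By the maximum principle, $\Psi/g_D=1+O(t)+o(1)$ throughout the layer. On $\Gamma$ we have $\mu=|\nabla\Psi|/|\nabla g_D|$. As $t$ is arbitrary, $\mu\to1$ uniformly.
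\end{proof}

\section{The Limiting Problem}\label{sec:limit}

In view of Proposition \ref{prop:apriori}, the limit of \eqref{eq:main} is
\begin{equation}\label{eq:sinh}
\Lambda u=\sinh u\quad\text{on }\R.
\end{equation}
This is the equation for pure capillary waves on deep water. For $|s|<1$ define $A=A(s)\in(-1,1)$, $k_0$ and $F_0$ by
\[
s=\frac{2A}{1+A^2},\qquad k_0(s)=\frac1{\sqrt{1-s^2}}=\frac{1+A^2}{1-A^2},\qquad F_0(s,t)=2\log\frac{1+Ae^{it}}{1-Ae^{it}}.
\]
Crapper's solutions \cite{Cra} are the functions
\[
U^0_a(\zeta)=\Rea F_0(s,t+k_0(s)\zeta),\qquad a=se^{it}.
\]
They depend smoothly on $a$ in the unit disc, and on the real axis $\tanh(U^0_a/2)=s\cos(t+k_0x)$.

Okamoto \cite{Oka} proved their uniqueness among periodic solutions with a positivity property. Okamoto and Sh\=oji \cite{OS} proved that no periodic solutions bifurcate from them. Our limits need not be periodic, so we need both facts on the whole line. The first proof below rests on a Riccati structure, which goes back to Tanveer \cite{Tan} and Crowdy \cite{Cro}, and on a comparison of hyperbolic metrics in the manner of Heins \cite{Hei}.

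\begin{lemma}\label{lem:liouville}
Every solution of \eqref{eq:sinh} which is bounded together with its derivatives is one of the $U^0_a$.
\end{lemma}

\begin{proof}
Let $f=u+i\theta$ be holomorphic in $y>0$. Solve
\[
\Theta_1'=\tfrac i2(\Theta_1+e^f\Theta_2),\qquad\Theta_2'=\tfrac i2(\Theta_2+e^{-f}\Theta_1),\qquad(\Theta_1,\Theta_2)(0)=(e^{i\theta(0)},1).
\]
Then $\Theta_1'=e^f\Theta_2'$. On the real axis $\theta_x=\sinh u$, so the solution there is
\[
\Theta_1=e^{i\theta(0)}\exp\Big(\frac i2\int_0^x(1+e^u)\Big),\qquad\Theta_2=\exp\Big(\frac i2\int_0^x(1+e^{-u})\Big).
\]
The functions $V_\pm=e^{-f/2}\Theta_1\pm e^{f/2}\Theta_2$ satisfy $V_+'=iV_+-\frac12f'V_-$ and $V_-'=-\frac12f'V_+$. Hence $\p_y|V|^2\le|f'||V|^2$. Since $|f'|\lesssim1/(1+y)$, the $\Theta_j$ grow at most polynomially. By the Phragm\'en--Lindel\"of principle, they map the half plane into the unit disc.

Put $\lambda_j=|\Theta_j'|/(1-|\Theta_j|^2)$ and
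\[
h=u+\log(1-|\Theta_2|^2)-\log(1-|\Theta_1|^2).
\]
Then $\lambda_1=e^h\lambda_2$, and $\Delta h=4(\lambda_1^2-\lambda_2^2)$ has the sign of $h$. Also $h\to0$ at the real axis. So $|h|$, extended by zero, is subharmonic in the plane. The Schwarz--Pick lemma gives $|h|\lesssim1+|\log y|+\log(1+|\zeta|)$. By the mean value inequality $|h|$ grows at most logarithmically. As it vanishes on a half plane, $h=0$.

Thus $\lambda_1=\lambda_2$, so $\Theta_1=M\circ\Theta_2$ for an automorphism $M$ of the disc. Then $e^f=M'(\Theta_2)$ and
\[
\Theta_2'=\tfrac i2\big(\Theta_2+M(\Theta_2)/M'(\Theta_2)\big).
\]
This quadratic vector field equals $\frac i2\Theta_2(1+1/|M'|)$ on the unit circle. It therefore generates a group of automorphisms conjugate to the rotations. So each $\Theta_j$ is an automorphism applied to $e^{ik\zeta}$, for some $k>0$. On the real axis it follows that
\[
1/|\Theta_j'|=\alpha_j+\Rea(\beta_je^{ikx}),\qquad\alpha_j>0,\qquad\alpha_j^2-|\beta_j|^2=k^{-2}.
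\]
But $1/|\Theta_1'|=1-\tanh(u/2)$ and $1/|\Theta_2'|=1+\tanh(u/2)$. Hence $\beta_1=-\beta_2$ and $\alpha_1=\alpha_2=1$, and $u=U^0_a$ with $a=\beta_2$.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $v$ be harmonic in $y>0$ and continuous up to the boundary, with $|v|\lesssim1+x^2$. If $-v_y=\cosh(U^0_a)\,v$ weakly on $y=0$, then $v=D_aU^0_a\cdot\dot a$ for some $\dot a\in\C=\R^2$.
\end{lemma}

\begin{proof}
Translate so that $a=s\ge0$, and dilate by $k_0$. Put $\varrho=A^2$ and $\gamma=1/k_0=(1-\varrho)/(1+\varrho)$. The explicit formula for $U_a^0$ turns the boundary condition into
\[
-v_y+\gamma v=g,\qquad g:=\frac{2(1-\varrho^2)}{1+\varrho^2-2\varrho\cos2x}\,v.
\]
Take Fourier transforms of tempered distributions in $x$. Since $v$ is bounded in $y$, we have $(|\xi|+\gamma)\hat v=\hat g$ for $\xi\ne0$. Hence
\begin{equation}\label{eq:rec}
(1+\varrho^2)\hat g(\xi)-\varrho\big(\hat g(\xi+2)+\hat g(\xi-2)\big)=\frac{2(1-\varrho^2)}{|\xi|+\gamma}\,\hat g(\xi),\qquad\xi\ne0.
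\end{equation}
If $\varrho>0$, the function $(\xi+\gamma)\varrho^{\xi/2}$ satisfies this recurrence at every $\xi\ge0$. Its discrete Wronskian with $\hat g$ is $2$-periodic on $\xi>0$. It tends to zero at infinity because $\hat g$ is tempered, so it vanishes. Together with the same argument for $\xi<0$, this gives
\begin{equation}\label{eq:2by2}
\begin{aligned}
(\xi-2+\gamma)\,\hat g(\xi)&=\varrho(\xi+\gamma)\,\hat g(\xi-2),\\
(\gamma-\xi)\,\hat g(\xi-2)&=\varrho(2-\xi+\gamma)\,\hat g(\xi),
\end{aligned}
\qquad0<\xi<2.
\end{equation}
For $\varrho=0$ these equations follow directly from \eqref{eq:rec}. The determinant of \eqref{eq:2by2} is $-(1-\varrho^2)(\xi-1)^2$. So its distributional solutions form a space of dimension at most two. By \eqref{eq:rec} they determine $\hat g$ outside $2\Zbb$.

The functions $D_aU^0_a\cdot\dot a$ form a two-dimensional space of solutions whose spectrum lies in the odd integers. After subtracting one of them, we may assume that $\hat g$ is supported in $2\Zbb$. Then some finite difference of $v$ with step $\pi$ vanishes on the axis, and by the growth condition it vanishes everywhere. If $v\ne0$, the last nonzero difference is a $\pi$-periodic solution. The Fourier coefficients of the corresponding $g$ satisfy \eqref{eq:rec} on all of $2\Zbb$, and hence \eqref{eq:2by2} at $\xi=0$. The determinant is nonzero there, so they all vanish. This is a contradiction.
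\end{proof}

\section{The Symmetric Drops}\label{sec:exist}

Fix $\bar s<1$ larger than both $s_*$ and $\tanh(C_0/2)$. We perturb Crapper's waves by the implicit function theorem, as was done for other problems in \cite{AAW,dB,HW}. Here we need the construction to be uniform down to zero amplitude.

We look for solutions $u(x)=\cU(kx)$ of \eqref{eq:main}, where $\cU(t)$ is even, is $2\pi$-periodic and has mean zero. Put $\nu=\eps/k$, write $f(\zeta)=F(k\zeta)$, and let $\Lambda$ act in the variable $t$. By \eqref{eq:Gmu2},
\[
G=1+\nu g,\qquad g=(\nu+\Lambda)^{-1}(e^F-1),\qquad\mu=\Rea(\overline Ge^F)-\Lambda\big(\Rea g+\tfrac\nu2|g|^2\big).
\]
Since $e^F-1$ has mean zero, these expressions depend smoothly on $(\cU,\nu)$ in H\"older spaces for $\nu$ near zero. At $\nu=0$ we have $G=\mu=1$. The equation reads
\begin{equation}\label{eq:periodic}
k(\Lambda\cU+\nu)=\tfrac12(b+|G|^2)e^{\cU}-\tfrac12\mu^2e^{-\cU}.
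\end{equation}

\begin{lemma}\label{lem:family}
For $|s|\le\bar s$ and small $|\nu|$, there are solutions $(\cU,k,b)$ of \eqref{eq:periodic} which depend smoothly on $(s,\nu)$ and equal $(\Rea F_0,k_0,0)$ at $\nu=0$. The first cosine coefficient of $\cU$ is $4A(s)$. Changing the sign of $s$ shifts $t$ by $\pi$ and leaves $k$ and $b$ unchanged. At $s=0$,
\[
\cU=0,\qquad\p_s\cU=2\cos t,\qquad k=(1-\nu^2)^{-1}.
\]
\end{lemma}

\begin{proof}
Equation \eqref{eq:periodic} has the trivial solutions $\cU=0$, $b=2k\nu$. Substitute $\cU=sW$ and $b=2k\nu+s\tilde b$, and divide by $s$. Require $W$ to be even, with mean zero and first cosine coefficient $4A(s)/s$. We get a smooth equation for $(W,k,\tilde b)$. Its linearization, as a map into even H\"older functions, is Fredholm of index zero. We check that it is injective at $\nu=0$.

At $s=0$ the linearization is $(\Lambda-1)\dot W+2\dot k\cos t-\dot{\tilde b}/2$, which is injective under the two constraints on $\dot W$. Let $s\ne0$. Since $k_0'(s)\ne0$, Lemma \ref{lem:linear} shows that the periodic kernel of $k\Lambda-\cosh\cU$ is spanned by the odd function $\cU_t$. So, without the constraints, the even kernel of the linearization in $(\cU,k,b)$ has dimension two. It is the tangent space of the family of solutions
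\[
\big(\Rea F_0(s,\cdot)-\tfrac12\log(1+b),\ \sqrt{1+b}\,k_0(s),\ b\big).
\]
No nonzero tangent vector preserves both the mean and the first cosine coefficient.

The implicit function theorem now gives the solutions, and local uniqueness gives the symmetry in $s$. Finally, the linearization of \eqref{eq:periodic} at a trivial solution multiplies $\cos jt$ by $k(j-\nu)-j/(j+\nu)$. Taking $j=1$ and using local uniqueness, we obtain the values at $s=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Take $\nu=1/m$ and $0\le s\le\bar s$. Then $u$ has period $2\pi/(m\eps)$. The boundary curve $Z=e^{it/m}G$ is closed and has the stated symmetries. With all derivatives in $(s,t)$, we have $m\log Z=it+4Ae^{it}/(1-Ae^{it})+O(1/m)$. That is,
\begin{equation}\label{eq:profile}
m\log|Z|=\frac{2\sqrt{1-s^2}}{1-s\cos t}-2+O(1/m),\qquad\vartheta:=m\arg Z=t+\frac{2s\sin t}{1-s\cos t}+O(1/m).
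\end{equation}
The first error is even and $2\pi$-periodic in $t$, and it vanishes at $s=0$. Its $t$-derivative is therefore $O(s|\sin t|/m)$. So for $s>0$ and large $m$, $|Z|$ is strictly decreasing on $[0,\pi]$.

The whole curve consists of $2m$ reflected and rotated copies of this piece. It is therefore simple if and only if $0<\vartheta<\pi$ for $0<t<\pi$. The first inequality always holds, by \eqref{eq:profile} and oddness. For the second, observe that
\begin{equation}\label{eq:gap}
(1+s\cos t)\,\frac{\pi-\vartheta(\pi-t)}{t}=1-sH(t)+O(1/m),\qquad H(t)=\frac{2\sin t}t-\cos t,
\end{equation}
with derivatives, for $0\le t\le\pi$. We have $H(0)=H(\pi)=1$ and $(t^2H')'=t^2\cos t$. So $H\ge1$, and $H$ has a single critical point in $(0,\pi)$. It is a nondegenerate maximum, with value $1/s_*$. In particular \eqref{eq:gap} is strictly decreasing in $s$. There is thus a number $s_m=s_*+O(1/m)$ such that \eqref{eq:gap} is positive for $s<s_m$, has exactly one zero, a double one, for $s=s_m$, and changes sign for $s_m<s\le\bar s$.

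Hence the curve bounds a rotating drop $D_{m,s}$ exactly when $s<s_m$. At $s=s_m$ it touches itself once on each of the $m$ rays through the troughs.

Since $2|D|=\int_\Gamma q$, the number $|D|/\pi$ is the mean of $\mu$. Therefore
\[
\We=\frac{(|D|/\pi)^{3/2}}\eps=m\big(\sqrt{1-s^2}+O(1/m)\big).
\]
The error is smooth and even in $s$, so $\We$ is strictly decreasing for $s\ge0$. At $s=0$ it equals $m/k=m-1/m$.
\end{proof}

\begin{rmk}\label{rmk:Q}
With $X=z$, identity \eqref{eq:var} reads $\eps\len(\Gamma)=b|D|+2\int_D|\nabla\Psi+z|^2$. On $D_{m,s}$, to leading order, $|D|=\pi$ and $\len(\Gamma)=2\pi(2k_0-1)$. The integral is the Dirichlet energy of the harmonic extension of $|z|^2/2$, which by \eqref{eq:profile} is $4\pi\eps(k_0-1/k_0)$ to leading order. Hence
\[
b/\eps=8/k_0-4k_0-2+O(1/m).
\]
So $Q$ changes sign near $k_0=(\sqrt{33}-1)/4\approx1.186<k_*$. At a given large Weber number we have $m=k_0\We+O(1)$, so about $64\%$ of the drops have $Q<0$. Under the normalization $Q=\sigma$ the conformal radius equals $b/(2\eps)$, and the drops of the arc shrink to a point before they touch themselves.
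\end{rmk}

\section{Uniqueness}\label{sec:unique}

Consider a sequence of rotating drops with $\We\to\infty$, written in the coordinates of Section \ref{sec:holo}. We shall prove that its members are eventually among the solutions of Lemma \ref{lem:family}.

\subsection{Local amplitude and phase}
For small $\eps$, solve $\nu k(s,\nu)=\eps$ for $\nu$. Lemma \ref{lem:family} then gives periodic solutions of \eqref{eq:main} with this value of $\eps$, with wave number $k(s)$ and with constant $b(s)$. In general they do not close up around the drop. Write their holomorphic extensions as
\[
f_a(\zeta)=F(s,t+k(s)\zeta),\qquad a=se^{it},\quad|a|\le\bar s.
\]
Translation by $x$ replaces $a$ by $ae^{ik(|a|)x}$. For these solutions,
\begin{equation}\label{eq:ref}
|k'(s)|\lesssim1,\qquad|b'(s)|\lesssim\eps,\qquad G=1+O(\eps),\qquad\mu=1+O(\eps).
\end{equation}
Since $F=2se^{it}+O(s^2)$, the map $a\mapsto f_a(iy)$ is $C^1$, also at $a=0$. Its $C^1$ norm is $\lesssim e^{-y/2}$. The same holds for its derivatives in $\zeta$, and as $\eps\to0$ these maps converge in $C^1$ to those of Crapper's family.

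Put $\Phi(a)=f_a'(iy_0)$. For $\eps=y_0=0$, $\Phi(a)$ is the value of $\p_xU^0_a+i\sinh U^0_a$ at the origin. This map is a diffeomorphism onto its image. Indeed, $\eta=\tanh(U_a^0/2)$ satisfies
\[
s^2=\frac{\eta^2+\eta_x^2}{1+\eta_x^2},\qquad a=\eta-i\eta_x\sqrt{1-s^2}\quad\text{at }x=0.
\]
We fix $y_0>0$ so small that $\Phi$ is a $C^1$ embedding of $\{|a|\le\bar s\}$ with uniformly Lipschitz inverse for all small $\eps\geq0$.

Now let $u$ be the solution given by one of the drops. By Proposition \ref{prop:apriori}, $u$ and $\Lambda u$ are bounded, so $u$ is bounded in $C^{0,1/2}$. If $u$ is bounded in $C^{j,1/2}$, then so are $G$ and $\mu$ by \eqref{eq:Gmu}, and \eqref{eq:main} bounds $u$ in $C^{j+1,1/2}$. Hence all derivatives of $u$ are bounded. By Lemma \ref{lem:liouville}, every sequence of translates has a subsequence which converges locally smoothly to some $U^0_a$ with $|a|\le\tanh(C_0/2)<\bar s$. We may therefore define the following functions, all of period $2\pi/\eps$ in $x$:
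\begin{gather*}
a(x)=\Phi^{-1}(f'(x+iy_0)),\qquad e(x)=a'(x)-ik(|a(x)|)a(x),\\
r(x,y)=f(x+iy)-f_{a(x)}(iy),\qquad h=\Rea r.
\end{gather*}
Differentiating the definition of $a$ gives
\begin{equation}\label{eq:e}
D\Phi(a(x))\,e(x)=f''(x+iy_0)-f''_{a(x)}(iy_0).
\end{equation}
By the local convergence just described,
\[
E:=\sup|e|+\sup|h(\cdot,0)|\to0.
\]

\begin{prop}\label{prop:E}
Along the sequence, $E=0$ eventually.
\end{prop}

Suppose instead that $E>0$ along a subsequence. For a fixed height $Y\ge0$, we write $\err$ for any quantity bounded by $Ce^{-Y/2}E+o(E)$, with $C$ independent of $Y$. We put $h_Y=h(\cdot,Y)$.

\begin{lemma}\label{lem:r}
For $y\ge Y\ge0$ we have $|h(\cdot,y)-P_{y-Y}*h_Y|\lesssim e^{-Y/2}E$. In particular $|h|\lesssim E$, and the mean of $h_Y$ is $\err$. Moreover
\[
|r|\lesssim E\omega(y),\qquad\omega(y)=\log\Big(2+\frac1{\eps y}\Big).
\]
\end{lemma}

\begin{proof}
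By the translation rule for $f_a$,
\[
\rho:=(\p_x+i\p_y)r=-D_af_{a(x)}(iy)\cdot e(x)=O(Ee^{-y/2}).
\]
Hence $\Delta h$ is the divergence of a field of size $O(Ee^{-y/2})$. Consider the Green function of the half plane above height $Y$, with pole at $(x,y)$. The modulus of its gradient has integral $\lesssim1+\log_+\big((y-Y)/|y-y'|\big)$ over the line at height $y'$. Integrating against $Ee^{-y'/2}$ gives the first estimate. Taking $Y=0$ gives $|h|\lesssim E$. Letting $y\to\infty$, where $r\to0$, gives the bound on the mean.

Since $r$ is periodic and vanishes at infinity, it is recovered from $\rho$ and $h(\cdot,0)$ by the Schwarz--Pompeiu formula on the half cylinder. The kernels are $O(\eps+|\zeta-\zeta'|^{-1})$ for $|x-x'|\le\pi/\eps$. Their integrals over a period are $\lesssim\omega(|y-y'|)$. The last estimate follows because $\int_0^\infty e^{-y'/2}\omega(|y-y'|)\,dy'\lesssim\omega(y)$.
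\end{proof}

\subsection{Comparison with a periodic solution}
Choose any base point on the real axis and translate it to $0$. All estimates below are uniform in this choice. Let $a_0=a(0)$ and $U=\Rea f_{a_0}$. Mark the quantities belonging to $U$ with a star, so that $a^*(x)=a_0e^{ik(|a_0|)x}$. From $|e|\le E$, periodicity and \eqref{eq:ref} we get
\begin{equation}\label{eq:drift}
\big||a(x)|-|a_0|\big|\lesssim E\min\{|x|,1/\eps\},\qquad|a(x)-a^*(x)|\lesssim E(1+x^2).
\end{equation}
The harmonic function $v=u-U$ therefore satisfies
\begin{equation}\label{eq:v}
|v|\lesssim E(1+x^2),\qquad\nabla v(0,y_0)=0,\qquad v(0,y)=h(0,y).
\end{equation}
Quadratic growth is not integrable against the Poisson kernel. The next lemma uses the fact that the growing part oscillates.

\begin{lemma}\label{lem:avg}
Let $K$ have Lipschitz constant one on $\{|a|\le\bar s\}$. For $x$ in a fixed bounded set,
\[
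\big|P_y*\big(K(a)-K(a^*)\big)(x)\big|\lesssim(1+y)E\log(1/\eps).
\]
\end{lemma}

\begin{proof}
Let $\bar K$ be the mean of $K$ over the circles $|a|=s$. Define $K_1$ and $K_2$, with zero circular means, by $k\,\p_tK_1=K-\bar K$ and $k\,\p_tK_2=K_1$. They are Lipschitz, since they are obtained by averaging over rotations with bounded weights and dividing by $k$. Along $a(x)$,
\[
\frac d{dx}K_1(a)=(K-\bar K)(a)+O(E),\qquad\frac d{dx}K_2(a)=K_1(a)+O(E).
\]
Along $a^*(x)$ the same holds without errors.

Use a fixed cutoff to split $P_y(x-\cdot)$ into a compactly supported part and a tail $T$ with $|T^{(j)}(x')|\lesssim(1+y)(1+|x'|)^{-2-j}$. The first part contributes $O(E)$. After two integrations by parts, the contribution of $K-\bar K$ to the tail is
\[
\int T''\big(K_2(a)-K_2(a^*)\big)+O((1+y)E)=O((1+y)E),
\]
by the second bound in \eqref{eq:drift}. By the first bound, $\bar K$ contributes $O((1+y)E\log(1/\eps))$.
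\end{proof}

Let $\cT=\eps(\eps+\Lambda)^{-1}=\eps\int_0^\infty e^{-\eps y}P_y\,dy$. This operator averages on the scale of the whole drop.

\begin{lemma}\label{lem:PQ}
For fixed $Y$, and $x$ in a fixed bounded set,
\begin{align*}
(\cP-\cP^*)(x)&=\tfrac12\big(b-b(|a_0|)\big)+\cT h_Y(0)+\err,\\
(\cQ-\cQ^*)(x)&=2\cT h_Y(0)+\err.
\end{align*}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:r} and \eqref{eq:drift}, for bounded $x$,
\[
e^{f(x+iy)}-e^{f_{a_0}(x+iy)}=r+O\big(E\omega e^{-y/2}+E^2\omega^2\big).
\]
Insert this in \eqref{eq:Gmu}. We have $\eps\int_0^\infty e^{-\eps y}\omega^2\,dy\lesssim1$ and $\eps\int_0^\infty e^{-y/2}\omega\,dy\to0$. Hence $G-G^*=\eps\int_0^\infty e^{-\eps y}r\,dy+o(E)$, and this is $O(E)$. By \eqref{eq:ref},
\begin{equation}\label{eq:dG}
\tfrac12\big(|G|^2-|G^*|^2\big)=\eps\int_0^\infty e^{-\eps y}h(x,y)\,dy+o(E).
\end{equation}
Next, for all $x$,
\[
e^{2u}-e^{2U}=2h+K_y(a)-K_y(a^*)+O(Ee^{-y/2}+E^2),
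\]
where $K_y(a)=\exp(2\Rea f_a(iy))$ has Lipschitz constant $\lesssim e^{-y/2}$. By Lemma \ref{lem:avg}, the terms with $K_y$ contribute $O(\eps E\log(1/\eps))$ to $\mu-\mu^*$. Therefore
\begin{equation}\label{eq:dmu}
\cQ-\cQ^*=4\eps\int_0^\infty e^{-2\eps y}\big(P_y*h(\cdot,y)\big)(x)\,dy+o(E).
\end{equation}
In \eqref{eq:dG} and \eqref{eq:dmu} the range $y\le Y$ contributes $o(E)$. For $y\ge Y$, replace $h(\cdot,y)$ by $P_{y-Y}*h_Y$, using Lemma \ref{lem:r}. The right sides become $\cT h_Y(x)+\err$ and $2\cT h_Y(x)+\err$. Finally $\cT h_Y(x)=\cT h_Y(0)+o(E)$, because $\|P_y(\cdot-x)-P_y\|_{L^1}\lesssim\min\{1,|x|/y\}$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Proposition \ref{prop:E}]
\emph{Step 1: the scale of one wavelength.} Subtracting the equations for $u$ and $U$ gives
\[
\Lambda v=\cP^*(e^u-e^U)-\cQ^*(e^{-u}-e^{-U})+(\cP-\cP^*)e^u-(\cQ-\cQ^*)e^{-u}.
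\]
Test this with a fixed nonnegative bump function. By Green's formula and \eqref{eq:v}, the left side gives $O(E)$. Lemma \ref{lem:PQ} then shows that $b-b(|a_0|)=O(E)$. Hence the numbers
\[
\alpha_1=(\cP-\cP^*)(0)/E,\qquad\alpha_2=(\cQ-\cQ^*)(0)/E
\]
are bounded. The functions $v/E$ and their Neumann data are locally bounded, so these functions are locally equicontinuous up to the boundary.

Take any sequence of base points, and pass to a subsequence along which $a_0$, $\alpha_1$, $\alpha_2$ and $v/E$ converge. Let $V$ be the limit of $v/E$, and keep the notation for the other limits, so that now $U=U^0_{a_0}$. Since $Y$ is arbitrary in Lemma \ref{lem:PQ}, $(\cP-\cP^*)/E$ and $(\cQ-\cQ^*)/E$ converge locally uniformly to constants. Therefore
\[
-V_y=\cosh(U)V+\alpha_1e^U-\alpha_2e^{-U}\quad\text{on }y=0,\qquad|V|\lesssim1+x^2.
\]
For constant $\cP$ and $\cQ$, the equation $\Lambda u=\cP e^u-\cQ e^{-u}$ has the solution $\frac12\log(\cQ/\cP)+U(2\sqrt{\cP\cQ}\,\zeta)$. Differentiating it gives a particular solution of the problem for $V$. By Lemma \ref{lem:linear},
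\begin{equation}\label{eq:V}
V=\alpha_2-\alpha_1+(\alpha_1+\alpha_2)(xU_x+yU_y)+D_aU^0_{a_0}\cdot\dot a.
\end{equation}
Since $\nabla V(0,y_0)=0$ and $D\Phi$ is invertible, $|\dot a|\lesssim|\alpha_1|+|\alpha_2|$.

The base points were arbitrary. So \eqref{eq:e}, \eqref{eq:v} and \eqref{eq:V} give, uniformly in the base point,
\begin{align}
|e(0)|+|h(0,0)|&\lesssim(|\alpha_1|+|\alpha_2|)E+o(E),\label{eq:A}\\
h_Y(0)&=(\alpha_2-\alpha_1)E+\err.\label{eq:B}
\end{align}

\emph{Step 2: the amplitude does not drift.} In \eqref{eq:V}, the only terms which grow in $x$ are multiples of $xU_x$. Hence
\[
\nabla V(x,y_0)=\gamma x\,\p_x\nabla U(x,y_0)+O(1)
\]
for a bounded real number $\gamma$. For fixed $x_1\geq1$ and far enough along the sequence, it follows that
\[
f'(x_1+iy_0)=f'_{a_0}(x_1+E\gamma x_1+iy_0)+O(E),
\]
with a constant independent of $x_1$. The first term on the right is the image under $\Phi$ of a point of modulus $|a_0|$. So $\big||a(x_1)|-|a(0)|\big|\lesssim E$, uniformly in the base point. Cover one period by steps of length $x_1$. We find that the oscillation of $|a|$ is $\lesssim E/(\eps x_1)+Ex_1$. As $x_1$ is arbitrary, it is $o(E/\eps)$. By \eqref{eq:ref}, there is a number $b_1$ independent of $x$ such that
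\begin{equation}\label{eq:C}
b-b(|a(x)|)=b_1+o(E)\quad\text{for all }x.
\end{equation}

\emph{Step 3: the scale of the drop.} Combine \eqref{eq:B}, \eqref{eq:C} and Lemma \ref{lem:PQ} at every base point. We obtain
\[
h_Y=\cT h_Y-\tfrac12b_1+\err\quad\text{on }\R.
\]
Since $\cT$ preserves means, $b_1=\err$. On functions of period $2\pi/\eps$ and mean zero, the inverse of $1-\cT$ is $1+\eps\Lambda^{-1}$. It is bounded on $L^\infty$ uniformly in $\eps$, because $\eps\Lambda^{-1}$ is convolution over one period with $-\frac\eps\pi\log|2\sin(\eps x/2)|$. The mean of $h_Y$ is $\err$ by Lemma \ref{lem:r}. Hence $h_Y=\err$.

By Lemma \ref{lem:PQ} and \eqref{eq:C}, both $\alpha_1E$ and $\alpha_2E$ are now $\err$ at every base point. Then \eqref{eq:A} gives
\[
E\le Ce^{-Y/2}E+o(E).
\]
For large $Y$ this contradicts $E>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Suppose that there are counterexamples with $\We\to\infty$. By Proposition \ref{prop:E}, eventually $e=0$ and $h(\cdot,0)=0$. This means that $u=\Rea f_{a(0)}$. After a rotation of the drop, $a(0)=s\in[0,\bar s]$.

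If $s=0$, the drop is a disc. If $s>0$, the least period of $u$ is $2\pi/k$, because the first cosine coefficient of $\cU$ is nonzero. As $2\pi/\eps$ is also a period, $m=k/\eps$ is an integer, and $m\to\infty$. So $u$ is the solution of Lemma \ref{lem:family} with $\nu=1/m$. Its boundary curve is simple, so $s<s_m$ by the proof of part (a). The drop is therefore $D_{m,s}$, a contradiction.

It remains to count. Drops with different $m$ have different numbers of crests. By part (a), the $m$-th arc contains a noncircular drop of Weber number $\We$ exactly when $W_m<\We<m-1/m$, and then it contains only one. Up to $O(1)$ values of $m$, this condition says that $\We<m<k_*\We$. The number of noncircular drops is thus $(k_*-1)\We+O(1)$.
\end{proof}

\end{document}
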